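\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\operatorname{Nm}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Integrality of quantum curves and the $K$-theory condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the arithmetic of the Eynard--Orantin recursion on a curve of arbitrary genus in $\bC^*\times\bC^*$. We show that if the symbol $\{X,Y\}$ is torsion in $K_2$, then the quantum curve has an integral expansion in $q-1$, where $q=e^\hbar$, and the open string partition function satisfies Ooguri--Vafa integrality to all orders, away from finitely many primes. At each good prime $p$ we prove an exact criterion: the quantum curve is $p$-integral and returns to the classical curve at a primitive $p$-th root of unity if and only if the $p$-adic regulator of the symbol vanishes. The results apply to the mirror curves of $[\bC^3/(\bZ/r\bZ)]$ and to immersed $A$-polynomial curves of knots.
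\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

The topological recursion of Eynard and Orantin \cite{EO} attaches to a curve $P(X,Y)=0$ in $\bC^*\times\bC^*$ a formal WKB series $\psi$ in a parameter $\hbar$, called the \emph{wave function}. On the mirror curve of a toric Calabi--Yau orbifold, the recursion computes open Gromov--Witten invariants \cite{BKMP,FLZ}. In an infinite framing limit it computes orbifold Hurwitz numbers, as shown by Bouchard, Hern\'andez Serrano, Liu and Mulase \cite{BHLM}.

One expects $\psi$ to satisfy a difference equation, the \emph{quantum curve}. For differential equations there are general theorems of this kind \cite{BoE,EGMO}. For curves in $\bC^*\times\bC^*$, Gukov and Su{\l}kowski \cite{GS} proposed that quantizability is decided by the \emph{$K$-theory condition}, which asks that the symbol $\{X,Y\}$ be torsion. This is the condition invoked in \cite{BHLM} before the $r$-Lambert curve is quantized. Its known effect is semi-classical, in that it constrains the periods of $\log Y\,d\log X$. It has not been clear what it says about the higher orders of the recursion.

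In this paper we show that it makes all of them integral. The coefficients of $\psi$ have factorial denominators. Under the $K$-theory condition, all but finitely many primes disappear from the denominators of the quantum curve once it is expanded in $e^\hbar-1$. The genus expansion then converges $p$-adically and can be evaluated at roots of unity. No enumerative interpretation of the curve is assumed, and its genus is arbitrary.

The use of Frobenius to explain integrality in the B-model is due to Kontsevich, Schwarz and Vologodsky \cite{KSV}, and an extension to all genera was conjectured for closed strings in \cite{SV}. For the disk amplitude, which is the leading order of our results, the theory is due to Schwarz, Vologodsky and Walcher \cite{SVW}. Statements to all orders are known for explicit $q$-series, such as the admissible series of Kontsevich and Soibelman \cite{KS1}; see also \cite{Zhu}. The closest earlier work is that of Garoufalidis, Scholze, Wheeler and Zagier \cite{GSWZ} on Gaussian integrals of $q$-Pochhammer symbols, from which we take the form of the congruence \eqref{eq:dwork}. The relation between $K_2$ and $q$-difference equations at roots of unity goes back to Kontsevich \cite{Kon}. For a general spectral curve no $q$-series or integral formula for $\psi$ is available, and we argue from the loop equations instead.

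\subsection{Main results}

Let $\Sigma$ be a smooth, projective, geometrically connected curve over a number field $K$. Let $X,Y$ be non-constant functions that generate $K(\Sigma)$, let $P(X,Y)=0$ be their irreducible equation, and put $x=\log X$, $y=\log Y$. The zeros and poles of $X$ are called \emph{punctures}. We assume that
\begin{itemize}
\item every zero or pole of $Y$ is a puncture;
\item the zeros of $dx$ are simple, and $dy$ does not vanish at any of them.
\end{itemize}
For a curve immersed in $\bC^*\times\bC^*$, both hold after a framing change $X\mapsto XY^f$, for all but finitely many $f$.

We fix a puncture $b$ and a theta characteristic $\kappa$ with $H^0(\Sigma,\kappa)=0$, and we enlarge $K$ so that both are defined over it. The non-perturbative wave function of \cite{EM,BE} with base point $b$, recalled in Section~\ref{sect:wave}, has the form
\[
\psi=\exp\Big(\frac{S_0}{\hbar}+S_1+\sum_{j\ge2}\hbar^{j-1}S_j\Big),\qquad dS_0=y\,dx,\qquad S_j\in K(\Sigma)\quad(j\ge2).
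\]
Put $q=e^\hbar$, $t=q-1$ and $\partial=d/dx$. The operator $\sigma=e^{\hbar\partial}$ replaces $X$ by $qX$. The quantum version of the function $Y$ is
\[
Y_q=\frac{\sigma\psi}{\psi}=Y+\sum_{j\ge1}R_j\,t^j,\qquad R_j\in K(\Sigma).
\]

Let $v$ be an unramified prime of $K$ over $p\ge5$, and embed $\cO_v$ in the Witt ring $W=W(\overline{\mathbb F}_p)$. We call $v$ \emph{good} if the following hold.
\begin{itemize}
\item The curve has a smooth proper model over $W$, on which the punctures and the zeros of $dx$ and $dy$ extend to disjoint sections.
\item We have $P\in W[X,Y]$. Each of $X$, $Y$, $\partial_XP$, $\partial_YP$, $dx$, $dy$ has a finite non-zero reduction, and $X,Y$ generate the function field of the special fiber.
\item The reduction of $\kappa$ has no non-zero section.
\end{itemize}
All but finitely many primes are good. Let $A$ be the completed local ring of the model at the generic point of the special fiber. A function is \emph{$v$-integral} if it lies in $A$.

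Our first result is the integrality of the quantum curve.

\begin{thm}\label{thm:integral}
Suppose that $\{X,Y\}$ is torsion in $K_2(\overline K(\Sigma))$. Then there is a positive integer $N$ with the following properties.
\begin{enumerate}
\item For every prime $v\nmid N$, all the functions $R_j$ are $v$-integral.
\item The wave function is annihilated by a finite sum
\[
\sum_{i,j}a_{ij}(q)\,X^i\sigma^j,\qquad a_{ij}\in\cO_K[1/N][[q-1]],
\]
such that $\sum a_{ij}(1)X^iY^j$ is a non-zero polynomial divisible by $P$.
\end{enumerate}
\end{thm}

\begin{rem}
The framed mirror curve of $[\bC^3/(\bZ/r\bZ)]$ used in \cite{BHLM} is $X^r=Y^{s+rf}(1-Y)$. Its genus is $\frac12\big(r+1-\gcd(r,s)-\gcd(r,s+1)\big)$. It satisfies our assumptions when $s+rf\ne0,-1$, and $2r\{X,Y\}=0$. The symbol is also torsion on every non-abelian component of the $A$-polynomial of a knot \cite{CCGLS}.
\end{rem}

Our next result identifies exactly what is needed at one prime. Let $\phi$ be the lift of Frobenius to $A[[t]]$ that is the Witt vector Frobenius on $W$ and satisfies $\phi(X)=X^p$ and $\phi(q)=q^p$. Write
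\[
\ell(u)=\frac1p\log\frac{u^p}{\phi(u)},\qquad \rho=\ell(Y)\,dx .
\]
The class of $\rho$ modulo $dA$ is the \emph{$p$-adic regulator} of the symbol, in the form given by Kato \cite{Kato}.

\begin{thm}\label{thm:criterion}
For a good prime $v$, the following are equivalent.
\begin{enumerate}
\item[(a)] The regulator vanishes, that is, $\rho=dG$ for some $G\in A$.
\item[(b)] We have $Y_q\in A[[t]]$, and for every $n\ge1$ and every primitive $p^n$-th root of unity $\zeta$,
\begin{equation}\label{eq:return}
\prod_{j=0}^{p^n-1}\sigma^j(Y_q)\Big|_{q=\zeta}=\phi^n(Y).
\end{equation}
\item[(c)] We have $Y_q\in A[[t]]$, and \eqref{eq:return} holds for $n=1$.
\end{enumerate}
In this case $G$ is regular at $b$, and with the normalization $G(b)=0$ we have
\begin{equation}\label{eq:dwork}
\frac G\hbar+\sum_{j\ge2}\hbar^{j-1}\big(S_j-p^{j-2}\phi(S_j)\big)\in\frac1{q-1}A[[q-1]].
\end{equation}
\end{thm}

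\begin{rem}
At $q=\zeta$ the operators $X^{p^n}$ and $\sigma^{p^n}$ commute. Equation \eqref{eq:return} says that they satisfy the equation of the classical curve, with coefficients twisted by Frobenius. The left-hand side of \eqref{eq:dwork} is $(1-\phi/p)\log\psi$, apart from the integral contribution of $S_1$.
\end{rem}

Our final result concerns any number of boundary components. Suppose that $X$ has a simple zero at $b$ and that $Y(b)=1$. Expansion at $b$ gives the open string partition function $Z(X_1,\dots,X_n;q)$, defined in \eqref{eq:Z}.

\begin{thm}\label{thm:OV}
If the regulator vanishes at a good prime $v$, then for every $n$
\[
(q-1)\Big(1-\frac\phi p\Big)\log Z\in W[[X_1,\dots,X_n,q-1]],\qquad \phi(X_i)=X_i^p.
\]
If $K=\bQ$ and $\{X,Y\}$ is torsion, then there is an $N$, independent of $n$, such that
\begin{equation}\label{eq:OV}
\log Z=\sum_{d\ge1}\frac{\Omega(X_1^d,\dots,X_n^d;q^d)}{d\,(q^d-1)},\qquad \Omega\in\bZ[1/N][[X_1,\dots,X_n,q-1]].
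\end{equation}
\end{thm}

Formula \eqref{eq:OV} is the multiple cover formula of Ooguri and Vafa \cite{OV}, completed at $q=1$.

\begin{rem}
Two things are not proved here. First, the coefficients in Theorems~\ref{thm:integral} and \ref{thm:OV} are power series in $q-1$. We do not obtain the polynomial operator with classical limit $P$ proposed in \cite{GS}. Second, the $K$-theory condition implies (a) at almost all primes, but in positive genus the reverse implication is an injectivity statement for $p$-adic regulators, which we do not establish.
\end{rem}

\subsection{Outline}

Section~\ref{sect:wave} recalls the wave function. In Section~\ref{sect:fourier} we characterize it by the regularity of its Fourier transform at the ramification points. Section~\ref{sect:frobenius} collects the facts we need about Frobenius and the regulator. The main step is in Section~\ref{sect:admissible}, where we show that \eqref{eq:return} singles out a lattice of WKB symbols, and that this lattice is compatible with the Fourier transform. The theorems are proved in Section~\ref{sect:proofs}.

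\section{The wave function}\label{sect:wave}

Embed $K$ in $\bC$. Let $h$ be the genus of $\Sigma$ and choose a symplectic basis $\mathcal A_i,\mathcal B_i$ of cycles. We write $\eta=(\eta_1,\dots,\eta_h)$ for the normalized holomorphic differentials, $\tau$ for the period matrix, and $E$ for the prime form. Let $\cR$ be the set of zeros of $dx$, and let $w\mapsto\bar w$ be the local deck transformation near a point of $\cR$.

Let $\omega_{g,n}$ be the Eynard--Orantin differentials with $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=d_1d_2\log E$. We use only the following properties \cite{EO,BEO}. For $2g-2+n>0$ they are symmetric and meromorphic. In each variable they have poles only at $\cR$, of order at most $6g-4+2n$, and they have no residues and no $\mathcal A$-periods. Moreover, for all $g,n\ge0$, the expressions
\begin{equation}\label{eq:loop}
\begin{gathered}
\frac{\omega_{g,n+1}(w,z_{[n]})+\omega_{g,n+1}(\bar w,z_{[n]})}{dx(w)},\\
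\frac1{dx(w)^2}\Big(\omega_{g-1,n+2}(w,\bar w,z_{[n]})+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=[n]}}\omega_{g_1,|I|+1}(w,z_I)\,\omega_{g_2,|J|+1}(\bar w,z_J)\Big)
\end{gathered}
\end{equation}
are holomorphic in $w$ at each point of $\cR$. The sum includes the unstable terms, and this fixes our sign convention.

For a real $1$-chain $\Gamma$ that avoids $\cR$, put
\[
F[\Gamma]=\sum_{\substack{n\ge1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\int_\Gamma\!\cdots\!\int_\Gamma\omega_{g,n}.
\]
Let $(\alpha,\beta)$ be the half-integer characteristic of $\kappa$, and put
\begin{equation}\label{eq:Theta}
\Theta[\Gamma]=\sum_{\nu\in\bZ^h+\alpha}\exp\Big(\pi i\,\nu\cdot\tau\nu+2\pi i\,\nu\cdot\Big(\beta+\int_\Gamma\eta\Big)+F[\Gamma+\nu\cdot\mathcal B]\Big).
\end{equation}
Each coefficient in $\hbar$ is a finite combination of derivatives of the theta function. The series $\Theta[0]$ is invertible because $H^0(\kappa)=0$.

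Taking for $\Gamma$ a sum of paths from $b$ to $z_1,\dots,z_n$, we define
\[
\Phi_n(z_1,\dots,z_n)=\frac{\Theta[\Gamma]}{\Theta[0]}\;\frac{\prod_{i<j}E(z_i,z_j)}{\prod_iE(z_i,b)^n},\qquad
\psi=e^{S_0/\hbar}\frac{\Phi_1}{\sqrt{dx}}.
\]
A shift of $\nu$ shows that $\Theta[\Gamma]$ has the same quasi-periodicity as the theta function. Hence the coefficients of $\Phi_n$ are meromorphic sections of $\kappa$ in each variable, as they are for $\hbar=0$ \cite{Fay}. They are antisymmetric. They have poles at $\cR$, a pole of order at most $n$ at $b$, and no other poles.

The leading term $\eps$ of $\Phi_1$ is the Szeg\H{o} kernel with pole at $b$, and $\Phi_1/\eps$ equals $1$ at $b$. Thus
\[
S_1=\tfrac12\log\Delta,\qquad \Delta=\eps^2/dx,\qquad \Phi_1=\eps\exp\sum_{j\ge2}\hbar^{j-1}S_j .
\]
In the situation of Theorem~\ref{thm:OV} we put $X_i=X(z_i)$ and $S_0=\int_by\,dx$, and define
\begin{equation}\label{eq:Z}
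Z=C\,\frac{\Phi_n}{\prod_{i<j}(X_i-X_j)}\prod_{i=1}^n\frac{X_i^n\,e^{S_0(z_i)/\hbar}}{\sqrt{dX_i}},
\end{equation}
where the constant $C$ makes $Z$ equal to $1$ at the origin.

\begin{rem}
In \cite{BE} the argument of the theta function is shifted by periods of $y\,dx/\hbar$. Under the $K$-theory condition this shift is constant along suitable sequences of values of $\hbar$. As in \cite{ABDKS2}, we keep the argument independent of $\hbar$.
\end{rem}

\section{The Fourier transform at a ramification point}\label{sect:fourier}

By a \emph{symbol} we mean a power series $f$ in $\hbar$ whose coefficients are sections of $\kappa$. It stands for the function $e^{S_0/\hbar}f/\sqrt{dx}$. Put $\nabla_xf=\sqrt{dx}\,\partial(f/\sqrt{dx})$, and define $\nabla_y$ in the same way with $y$ in place of $x$. The operators $X$ and $\sigma$ act on symbols as
\[
\hat X=X,\qquad \hat Y=\exp(y+\hbar\nabla_x).
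\]

The formal Fourier transform is
\[
(Tf)(z)=\mathrm{const}\cdot\sqrt{dy(z)}\int f(\xi)\sqrt{dx(\xi)}\,\exp\Big(\frac1\hbar\int_z^\xi\big(y-y(z)\big)dx\Big).
\]
The integral is expanded by stationary phase at $\xi=z$ and normalized so that $T=1+O(\hbar)$. Each coefficient of $T$ is a polynomial in $\nabla_x$ with coefficients in $\bQ[(\partial y)^{-1},\partial^2y,\partial^3y,\dots]$. So it is defined over $K$, and it is regular away from the punctures and the zeros of $dx$ and $dy$. Differentiation under the integral and integration by parts give
\begin{equation}\label{eq:intertwine}
T\,c(x)=c(x-\hbar\nabla_y)\,T,\qquad T\,(y+\hbar\nabla_x)=y\,T,
\end{equation}
for every locally defined holomorphic function $c$.

\begin{Def}
A meromorphic symbol $f$ is \emph{$T$-regular} if no coefficient of $Tf$ has a pole at a point of $\cR$.
\end{Def}

The next proposition is a form of the $x$--$y$ swap of \cite{ABDKS1,ABDKS2}, and it agrees with the picture proposed in \cite{KS2}. We give a direct proof. Second order equations of the kind it uses appear in \cite{EGMO,HS}.

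\begin{prop}\label{prop:regular}
The symbol $\Phi_n$ is $T$-regular in each variable.
\end{prop}

\begin{proof}
Fix $a\in\cR$ and general points $z_2,\dots,z_n$, and write $z=z_1$. It suffices to treat one term of \eqref{eq:Theta}. We absorb $\nu\cdot\mathcal B$ into $\Gamma$, and we let $\chi_0(z)$ be the corresponding term of $e^{S_0(z)/\hbar}\Phi_n/\sqrt{dx(z)}$.

For distinct points $w_1,\dots,w_m$, define
\[
J(w_1)\cdots J(w_m)\chi_0=\chi_0\sum_{\text{partitions of }[m]}\ \prod_{\text{blocks }I}c_I,
\]
where
\[
c_I=\sum_{g,k\ge0}\frac{\hbar^{2g-2+|I|+k}}{k!}\int_\Gamma\!\cdots\!\int_\Gamma\frac{\omega_{g,|I|+k}(w_I,\cdot)}{\prod_{i\in I}dx(w_i)} .
\]
Put $j(w)=J(w)-y(w)/\hbar$. Let $\mathcal S$ be the set of all functions $\chi=j(w_1)\cdots j(w_m)\chi_0$, with $m\ge0$ and the $w_i$ fixed away from $\cR$, the punctures and $z_2,\dots,z_n$. Their symbols $f_\chi$ are power series in $\hbar$. Only stable terms have a pole at $z=a$, and each of them carries a positive power of $\hbar$. Therefore the pole order at $a$ of the coefficient of $\hbar^k$ in $Tf_\chi$ is bounded in terms of $k$ alone.

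Fix $\chi\in\mathcal S$ and a small disk $D$ around $a$ that is stable under the deck transformation. Let $z\in D\setminus\{a\}$, and write $x=x(z)$. The functions
\[
Q_1=\big(J(w)+J(\bar w)\big)\chi,\qquad Q_2=J(w)J(\bar w)\chi
\]
of $w\in D$ are meromorphic functions of $x(w)$. Integrating \eqref{eq:loop} over $\Gamma$ and summing shows that they are regular at $w=a$. So their only pole is at $x(w)=x$. In the coordinate $x$ we have $E(w,z)=(x(w)-x)(1+O((x(w)-x)^2))$. It follows from the definitions that, as $w\to z$,
\[
J(w)\chi=\frac{\chi}{x(w)-x}+\partial\chi+O(x(w)-x).
\]
The same expansion holds with the further insertion $J(\bar w)$. Hence the constant terms $I_1$ and $I_2$ of the Laurent expansions of $Q_1$ and $Q_2$ are
\[
I_1=\partial\chi+J(\bar z)\chi,\qquad I_2=\partial\big(J(\bar z)\chi\big),
\]
and so $\partial^2\chi-\partial I_1+I_2=0$. On the other hand,
\[
I_k=\frac1{2\pi i}\oint\frac{Q_k\,dx(w)}{x(w)-x},
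\]
where the contour is the boundary of $x(D)$. We substitute $J=y/\hbar+j$ and put $e_1(x)=y+\bar y$ and $e_2(x)=y\bar y$, where $\bar y=y(\bar z)$. This gives
\begin{multline}\label{eq:ode}
\hbar^2\partial^2\chi-\hbar\partial(e_1\chi)+e_2\chi
=\frac{\hbar}{2\pi i}\oint\Big[\hbar\partial\,\frac{(j(w)+j(\bar w))\chi}{x(w)-x}\\
-\frac{\big(y(w)j(\bar w)+y(\bar w)j(w)+\hbar\, j(w)j(\bar w)\big)\chi}{x(w)-x}\Big]dx(w).
\end{multline}

Now pass to symbols and apply $T$. By \eqref{eq:intertwine}, the right-hand side becomes $\hbar$ times an integral of symbols $Tf_{\chi'}$, with $\chi'\in\mathcal S$, acted on by differential operators regular at $a$. Modulo $\hbar$ these operators are multiplications. The left-hand side becomes
\[
\big(y^2-y\,e_1(x-\hbar\nabla_y)+e_2(x-\hbar\nabla_y)\big)Tf_\chi
=\hbar\big((y-\bar y)(\partial y)\nabla_y+c+O(\hbar)\big)Tf_\chi ,
\]
where $c$ is a function and all coefficients are regular at $a$. The function $(y-\bar y)\partial y$ does not vanish at $a$.

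Suppose that some $Tf_\chi$ has a pole at $a$. Let $\hbar^k$ be the lowest order at which this occurs in $\mathcal S$, and choose $\chi$ for which the pole at that order has the largest order $M$. At order $\hbar^{k+1}$, the left-hand side has a pole of order $M+1$, while the right-hand side has a pole of order at most $M$. This is a contradiction.
\end{proof}

For a field $L\supset K$, let $V_n(L)$ be the module of $T$-regular rational symbols over $L$ whose only pole outside $\cR$ is at $b$, of order at most $n$.

\begin{lem}\label{lem:V}
An element of $V_n(L)$ is determined by its polar part at $b$, and this polar part can be prescribed arbitrarily. If $f_1,\dots,f_n$ is a basis of $V_n(\bC)$ over $\bC[[\hbar]]$, then $\Phi_n$ is a multiple of $\det f_i(z_j)$ by an element of $\bC[[\hbar]]$.
\end{lem}

\begin{proof}
Since $T=1+O(\hbar)$, $T$-regularity prescribes the polar parts at $\cR$ of each coefficient in terms of the earlier coefficients. Since $H^0(\kappa)=H^1(\kappa)=0$, there is exactly one rational section with given polar parts. This proves the first claim. The second follows from Proposition~\ref{prop:regular} and antisymmetry.
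\end{proof}

In particular, $\Phi_1$ lies in $V_1(K)$ after rescaling by a constant, so $S_j\in K(\Sigma)$ for $j\ge2$. Likewise $Z$ has coefficients in $K$, and it can be computed from any basis of any $V_n(L)$. From now on the argument is algebraic.

\section{The Frobenius map and the regulator}\label{sect:frobenius}

Fix a good prime $v$, and put $L=W[1/p]$ and $\cE=A[1/p]$. We rescale $\eps$ and the isomorphism of $\kappa^2$ with the canonical bundle by constants, so that $\eps$ generates $\kappa\otimes A$ and $\Delta\in A^\times$. For a closed point $a$ of the special fiber, let $A_a\subset A$ be the $p$-adic completion of the local ring at $a$. We call $a$ a \emph{ramification point} if it is the reduction of a point of $\cR$.

\subsection{Traces and norms}

The ring $A$ is formally \'etale over $W[X]$. Therefore $\sigma$ preserves $A[[t]]$ and is the identity modulo $t$. We have $\partial\phi=p\phi\partial$ and $\phi(\hbar)=p\hbar$, so $\sigma\phi=\phi\sigma$.

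For $m=p^n$ there is a decomposition
\[
A=\bigoplus_{i=0}^{m-1}X^i\phi^n(A).
\]
Let $\pi_n$ be the projection to the summand $i=0$, extended to power series coefficientwise. It commutes with $\partial$, and $\pi_n\pi_j=\pi_n$ for $j\le n$.

When $q$ is a primitive $m$-th root of unity $\zeta$, the operator $\sigma$ acts on the $i$-th summand by $\zeta^i$. Thus $\sum_{j<m}\sigma^j=m\pi_n$ on the domain $A[\zeta]$. For $u\in A[[t]]$ put
\[
\Nm_n(u)=\prod_{j<m}\sigma^j(u)\Big|_{q=\zeta}.
\]
For $n\ge1$ we have
\begin{equation}\label{eq:norm}
\Nm_n(\phi u)=\phi\big(\Nm_{n-1}u\big)^p,\qquad \Nm_n(u)\equiv\phi^n(u|_{t=0})\pmod p .
\end{equation}
The first formula follows from $\sigma\phi=\phi\sigma$. For the second, a circulant determinant of size $m$ is congruent modulo $p$ to the $m$-th power of the sum of a row, and $(\zeta-1)^m\equiv0$.

\begin{lem}\label{lem:primitive}
Let $f\in\cE$. If $\pi_j(\partial f)\in p^jA$ for $0\le j<n$, then $f-\pi_nf\in A$. If this holds for all $j$, then $f\in A+L$.
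\end{lem}

\begin{proof}
We have $\partial\phi^j(X^i\phi g)=p^j\phi^j\big(X^i\phi(ig+p\,\partial g)\big)$. Taking $0<i<p$, we see that $\partial$ acts on $(\pi_j-\pi_{j+1})A$ as $p^j$ times an automorphism. So $(\pi_j-\pi_{j+1})f\in A$ for $j<n$, which is the first claim.

For the second, suppose that $p^Mf\in A$ with $M>0$. The reduction of $p^Mf$ is a $p^n$-th power for every $n$, so it is constant. Subtracting a constant from $f$ lowers $M$.
\end{proof}

We also need a form of Dwork's lemma. The map $\ell$ is defined on the group $A^\times(1+t\cE[[t]])$.

\begin{lem}\label{lem:dwork}
Let $u\in A^\times(1+t\cE[[t]])$. If $u\in A[[t]]$, then $\ell(u)\in A[[t]]$. The converse holds if the coefficient of $t$ in $u$ lies in $A$.
\end{lem}

\begin{proof}
If $u$ is integral, then $u^p\equiv\phi(u)$ modulo $p$. Conversely, suppose that $u$ is integral modulo $t^k$, with $k\ge2$. After division by an integral unit, $u=1+t^kf+\cdots$. Then $\ell(u)=t^k(f-p^{k-1}\phi f)+\cdots$, which forces $f\in A$.
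\end{proof}

\subsection{The regulator}

The Fourier transform exchanges the pair $(X,Y)$ with the pair $(Y,X^{-1})$. We mark objects attached to the second pair by $\vee$. Thus $\phi^\vee(Y)=Y^p$ and $\rho^\vee=-\ell^\vee(X)\,dy$. The following lemma is standard \cite{Kato,Col}, and we include its proof.

\begin{lem}\label{lem:regulator}
We have $\rho-\rho^\vee\in dA$. If $\{X,Y\}$ is torsion, then $\rho\in dA$ for all but finitely many $v$.
\end{lem}

\begin{proof}
For any lift $\phi$ of Frobenius and $f,g\in A^\times$, put
\[
\langle f,g\rangle_\phi=\ell(f)\,d\log g-\ell(g)\,\phi(d\log f)/p .
\]
This pairing is bimultiplicative. For the pair $(Y,X)$, our two lifts give $\rho$ and $\rho^\vee$. We show that its class modulo $dA$ does not depend on the lift.

Given lifts $\phi$ and $\phi'$, put $\delta=(\phi'X-\phi X)/p$. Interpolate between them by the lifts $\phi_s$ with $\phi_sX=\phi X+sp\delta$. Then $\ell_s(f)=\ell(f)-u_f$, where
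\[
u_f=\sum_{j\ge1}\frac{p^{j-1}}{j!}(s\delta)^j\,\phi(\partial_X^j\log f).
\]
Write a dot for $d/ds$. Both $\dot u_f$ and $\phi_s(d\log f)$ are multiples of $\phi_s(\partial_X\log f)$ by factors independent of $f$. Hence $\dot u_g\,\phi_s(d\log f)=\dot u_f\,\phi_s(d\log g)$, and
\[
\frac d{ds}\langle f,g\rangle_{\phi_s}=-d\big(\dot u_f\,\ell_s(g)\big).
\]
The integral of $\dot u_f\ell_s(g)$ from $0$ to $1$ lies in $A$, because the numbers $p^{j-2}/j!$ for $j\ge2$ are $p$-integral and tend to zero. This proves the independence, and with it the first claim.

Next let $f$ and $1-f$ be units. If $f$ is constant, then $\langle1-f,f\rangle=0$. If $df\not\equiv0$ modulo $p$, choose the lift with $\phi f=f^p$. Then $\langle1-f,f\rangle=-d\lambda(f)$, where
\[
\lambda(f)=\lim_{n\to\infty}\frac1{1-f^{p^n}}\sum_{0<j<p^n,\ p\nmid j}\frac{f^j}{j^2}\in A .
\]
Both the convergence and the identity can be checked in $\bZ_p[[f]]$, with $f$ an indeterminate.

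By Matsumoto's theorem, if the symbol is torsion, then a non-zero multiple of $Y\otimes X$ is a finite sum $\sum\pm(1-f_i)\otimes f_i$. This identity holds in the tensor square of a finitely generated subgroup of $\overline K(\Sigma)^\times$. For almost all $v$, that subgroup lies in $A^\times$, the multiple is prime to $p$, and each non-constant $f_i$ has $df_i\not\equiv0$.
\end{proof}

\begin{lem}\label{lem:local}
If $a$ is not a ramification point, then $\phi$ preserves $A_a$, and every $G\in\cE$ with $dG=\rho$ lies in $A_a[1/p]$. If $a$ is a ramification point, the same holds for $\phi^\vee$ and $\rho^\vee$.
\end{lem}

\begin{proof}
Let $a$ not be a ramification point. Let $z$ be an equation of a section through $a$, chosen to be the puncture if there is one. Away from the punctures $X$ is \'etale at $a$, so $\phi$ preserves $A_a$. At a puncture $z\,\partial_z\log X$ is a unit, so Hensel's lemma solves $\phi X=X^p$ with $\phi z\in z^p(1+pA_a)$.

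In both cases $\ell(Y)\in A_a$, and therefore $\rho\in A_a\,dz/z$. Write $G$ as an element of $A_a[1/p]$ plus a series $\sum_{j<0}c_jz^j$ with $c_j\in L$. The equation $dG=\rho$ gives $jc_j=0$. At a ramification point $Y$ is \'etale and $X,Y$ are units, so the same argument applies to the second pair.
\end{proof}

\section{The admissible symbols}\label{sect:admissible}

In this section we assume that $\rho=dG$ with $G\in A$. By Lemma~\ref{lem:local} we may normalize $G(b)=0$. We consider symbols $f=u\eps$ with $u\in A^\times(1+t\cE[[t]])$. For such a symbol put
\begin{equation}\label{eq:multiplier}
Y[f]=\frac{\hat Yf}f=Y\exp\Big(\sum_{j\ge1}\frac{\hbar^j\partial^jy}{(j+1)!}\Big)\Big(\frac{\sigma\Delta}\Delta\Big)^{1/2}\frac{\sigma u}u .
\end{equation}
Thus $Y_q=Y[\Phi_1]$. From $\partial G=\ell(Y)$ we obtain
\begin{equation}\label{eq:ellY}
\ell(Y[f])=(\sigma-1)\Big(\frac G\hbar+\frac12\ell(\Delta)+\ell(u)\Big).
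\end{equation}

\begin{Def}
The symbol $f$ is \emph{admissible} if $Y[f]\in A[[t]]$ and $\Nm_nY[f]=\phi^n(Y)$ for all $n\ge1$.
\end{Def}

Admissibility is preserved under multiplication by a unit of $A[[t]]$, and by a constant series in $1+tL[[t]]$.

\subsection{Existence and uniqueness}

Define rational numbers $\gamma_k$ and a series $U$ by
\[
\frac1t+\frac12-\frac t{12}-\frac1\hbar=\sum_{k\ge2}\gamma_k\hbar^k,\qquad
U=\exp\Big(\sum_{k\ge2}\gamma_k\hbar^k\sum_{j\ge0}p^{(k-1)j}\phi^j(G)\Big).
\]
The inner sums converge in $A$, and they telescope under $1-\phi/p$. Hence
\begin{equation}\label{eq:U}
\frac G\hbar+\ell(U)=G\Big(\frac1t+\frac12-\frac t{12}\Big)\in t^{-1}A[[t]].
\end{equation}
By Lemma~\ref{lem:local}, the coefficients of $U$ lie in $A_a[1/p]$ whenever $a$ is not a ramification point. Since $\phi$ preserves the ideal of $b$, we have $U(b)=1$.

\begin{prop}\label{prop:exist}
The symbol $U\eps$ is admissible.
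\end{prop}

\begin{proof}
Put $R=Y[U\eps]$. By \eqref{eq:ellY} and \eqref{eq:U}, we have $\ell(R)=(\sigma-1)H$ with $H\in t^{-1}A[[t]]$. So $\ell(R)$ is integral. The coefficient of $t$ in $R$ is $\frac12Y\partial\log(Y\Delta)$, which lies in $A$. Lemma~\ref{lem:dwork} gives $R\in A[[t]]$.

We prove $\Nm_nR=\phi^n(Y)$ by induction, the case $n=0$ being trivial. The trace of $(\sigma-1)H$ at $q=\zeta$ is zero. Taking norms in $R^p=\phi(R)e^{p\ell(R)}$ and using \eqref{eq:norm}, we find that $(\Nm_nR)^p=\phi^n(Y)^p$. The ratio $\Nm_nR/\phi^n(Y)$ is thus a $p$-th root of unity. It is congruent to $1$ modulo $p$ by \eqref{eq:norm}, so it equals $1$.
\end{proof}

\begin{prop}\label{prop:unique}
The ratio of two admissible symbols is the product of a unit of $A[[t]]$ and an element of $1+tL[[t]]$.
\end{prop}

\begin{proof}
Let $u$ be the ratio. Suppose that, after division by factors of the two kinds, $u=1+t^kf+\cdots$ with $k\ge1$. It suffices to show that $f\in A+L$, for then we can increase $k$ and pass to the $t$-adic limit.

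The series $w=\sigma u/u$ is integral, and $\Nm_nw=1$ for all $n$. Hence $\ell(w)$ is integral. By \eqref{eq:norm}, its trace vanishes at every primitive $p^n$-th root of unity, for all $n\ge1$. Since $\pi_n=\pi_n\pi_j$ for $j\le n$, the series $\pi_n\ell(w)$ vanishes at every $p^n$-th root of unity other than $1$. By Weierstrass division,
\[
\pi_n\ell(w)\in\frac{q^{p^n}-1}{q-1}\,A[[t]].
\]
The polynomial on the right has constant term $p^n$ in $t$, and
\[
\ell(w)=t^{k+1}\,\partial\big(f-p^{k-1}\phi f\big)+\cdots .
\]
So $\pi_n\partial(f-p^{k-1}\phi f)\in p^nA$ for all $n\ge0$. Lemma~\ref{lem:primitive} gives $f-p^{k-1}\phi f\in A+L$.

Suppose that $p^Mf\in A$ with $M>0$, and let $g$ be its reduction. If $k\ge2$, then $g$ is constant. If $k=1$, then $g-g^p$ is constant, so again $g$ is constant. Subtracting a constant from $f$ lowers $M$, and therefore $f\in A+L$.
\end{proof}

\subsection{Invariance under the Fourier transform}

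By Lemma~\ref{lem:regulator}, the form $\rho^\vee$ has a primitive in $A$. From any such primitive we construct $U^\vee$ in the same way, and $U^\vee\eps$ is admissible for the pair $(Y,X^{-1})$. The coefficients of $U^\vee$ lie in $A_a[1/p]$ at every ramification point $a$.

The operator $T$ has factorial denominators. Nevertheless, it matches the two lattices that we have constructed.

\begin{prop}\label{prop:fourier}
There is a series $c\in1+tL[[t]]$ such that
\[
T\big(A[[t]]\,U\eps\big)=c\,A[[t]]\,U^\vee\eps .
\]
\end{prop}

\begin{proof}
Put $f=T^{-1}(U^\vee\eps)$ and $\mathcal M=T^{-1}(A[[t]]U^\vee\eps)$. By Propositions~\ref{prop:exist} and \ref{prop:unique}, it suffices to show that $f$ is admissible and that $\mathcal M=A[[t]]f$.

By \eqref{eq:intertwine}, $T$ carries $\hat Y$ to $\hat X^\vee$ and $\hat X^{-1}$ to $\hat Y^\vee$. Hence $\mathcal M$ is stable under $\hat X^{\pm1}$ and $\hat Y^{\pm1}$. On $\mathcal M/t\mathcal M=A\eps$, the operators $\hat X$ and $\hat Y$ act as $X$ and $Y$. A polynomial in $W[X]$ with non-zero reduction therefore acts bijectively on $\mathcal M$.

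Let $A_0$ be the completion of $W[X]_{(p)}$. The module $\mathcal M$ is $p$-adically complete, and it is bounded modulo each power of $t$. So it is stable under multiplication by $A_0[[t]]$. Since $v$ is good, $A=A_0[Y]$ is finite \'etale over $A_0$, say of degree $d$. Thus $f,\hat Yf,\dots,\hat Y^{d-1}f$ is a basis of $\mathcal M$ over $A_0[[t]]$.

Put $R=Y[f]$. Expressing $\hat Y^df$ in this basis and dividing by $f$, we get
\[
\sum_{j=0}^da_j\,R\,\sigma(R)\cdots\sigma^{j-1}(R)=0,\qquad a_j\in A_0[[t]],\quad a_d=1 .
\]
At $t=0$ this is the minimal equation $\mu(Y)=0$, and $\mu'(Y)$ is a unit. If $R$ is integral modulo $t^k$, the equation shows that $\mu'(Y)$ times the coefficient of $t^k$ in $R$ is integral. So $R\in A[[t]]$. The products $R\cdots\sigma^{j-1}(R)$ with $0\le j<d$ then form a basis of $A[[t]]$ over $A_0[[t]]$, and $\mathcal M=A[[t]]f$.

Now set $q=\zeta$, a primitive root of unity of order $m=p^n$. On the specialization of $T\mathcal M$, the operators $\hat X^m$ and $\hat Y^m$ become multiplication by $(\phi^\vee)^n(X)$ and $(\phi^\vee)^n(Y)$, because $U^\vee\eps$ is admissible. Let $P^{(n)}$ be obtained by applying $\phi^n$ to the coefficients of $P$. Then $P^{(n)}(\hat X^m,\hat Y^m)=0$ on the specialization of $\mathcal M$. There the same operators are multiplication by $X^m$ and $\Nm_nR$. Hence
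\[
P^{(n)}(X^m,\Nm_nR)=0=P^{(n)}\big(X^m,\phi^n(Y)\big).
\]
The two roots are congruent modulo $p$ by \eqref{eq:norm}, and $\partial_YP$ is a unit. By Hensel's lemma they are equal, so $f$ is admissible.
\end{proof}

\section{The integrality theorems}\label{sect:proofs}

\subsection{The global sections}

We now combine the lattice with the characterization of Section~\ref{sect:fourier}.

\begin{prop}\label{prop:global}
Suppose that $\rho\in dA$. Let $f\in V_n(L)$, and suppose that the polar part of $f/U$ at $b$ has coefficients in $W[[t]]$. Then $f\in A[[t]]\,U\eps$.
\end{prop}

\begin{proof}
Put $\Lambda=A[[t]]U\eps$ and $\kappa_a=\kappa(nb)\otimes A_a$. If $a$ is not a ramification point, define
\[
\Lambda_a=U\kappa_a[[t]],\qquad \mathcal L_a=\kappa_a[1/p][[t]].
\]
If $a$ is a ramification point, define
\[
\Lambda_a=T^{-1}\big(c\,U^\vee\kappa_a[[t]]\big),\qquad \mathcal L_a=T^{-1}\big(\kappa_a[1/p][[t]]\big).
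\]
In both cases $\Lambda_a\subset\mathcal L_a$, and their reductions modulo $t$ are $\kappa_a$ and $\kappa_a[1/p]$. Proposition~\ref{prop:fourier} gives $\Lambda_a\subset\Lambda$. Since $f$ is $T$-regular and $v$ is good, $f\in\mathcal L_a$ for every $a$.

We prove by induction on $k$ that, for every $a$,
\[
f=\lambda_a+t^kf_a,\qquad\lambda_a\in\Lambda_a,\quad f_a\in\mathcal L_a .
\]
This is trivial for $k=0$. Assume it for $k$, and let $g_a\in\kappa_a[1/p]$ be the leading term of $f_a$. Since $t^k(f_a-f_{a'})\in\Lambda$, we have $g_a-g_{a'}\in A\eps$. When $a$ is the reduction of $b$, the polar part of $g_a$ is integral by hypothesis.

Let $M\ge0$ be minimal with $p^Mg_a\in A\eps$. It does not depend on $a$, and $p^Mg_a\in\kappa_a$. If $M>0$, the reductions of the $p^Mg_a$ agree with each other and have no pole at $b$. They define a non-zero regular section of $\kappa$ on the special fiber, which is impossible. So $g_a\in\kappa_a$. Lifting $g_a$ to $\Lambda_a$ completes the induction step. Thus $f$ lies in $\Lambda$ modulo every power of $t$.
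\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

Assume (a). Since $U(b)=1$, the symbol $\Phi_1/U$ has the same polar part at $b$ as $\eps$. Proposition~\ref{prop:global} gives
\[
\Phi_1=w\,U\eps,\qquad w\in1+tA[[t]].
\]
So $\Phi_1$ is admissible, which is (b). The sum over $j$ in \eqref{eq:dwork} equals $\ell(wU)$, and the congruence follows from \eqref{eq:U}. It is clear that (b) implies (c).

Assume (c). By \eqref{eq:multiplier},
\begin{equation}\label{eq:H}
\log\frac{Y_q}Y=\frac\hbar2\,\partial\log(Y\Delta)+\partial H,\qquad H=\sum_{j\ge2}H_jt^j,\quad H_j\in K(\Sigma).
\end{equation}
The poles of the $H_j$ lie in a fixed finite set. By the pole bounds for $\omega_{g,n}$, the degree of $H_j$ grows at most polynomially in $j$.

We first show that $H$ converges for $|t|<1$, after a constant is subtracted from each $H_j$. Since $Y_q$ is integral, $\partial H_j\in p^{-i}A$ with $p^i\le j$. Choose the constant so that $p^MH_j\in A$ with $M\ge0$ as small as possible, and suppose that $M>i$. The reduction of $p^MH_j$ is then non-constant. By Lemma~\ref{lem:primitive}, applied to $p^{M-1}H_j$, it is a $p^{M-i}$-th power. So $p^{M-i}\le\deg H_j$. In all cases $p^M$ grows at most polynomially in $j$, which gives the convergence.

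We may therefore evaluate \eqref{eq:H} at a primitive $p$-th root of unity $\zeta$, where $\hbar=\log\zeta=0$. Taking the trace gives
\[
\log\frac{\Nm_1Y_q}{\Nm_1Y}=p\,\partial\pi_1H(\zeta).
\]
Taking norms in $Y^p=\phi(Y)e^{p\ell(Y)}$ gives $\log(\Nm_1Y/\phi Y)=p\,\pi_1\ell(Y)$. Hence (c) implies $\pi_1\ell(Y)=-\partial\pi_1H(\zeta)$. Since $\partial$ is bijective on $(1-\pi_1)A$, the form $\rho$ has a primitive in $\cE(\zeta)$. Averaging over the Galois group gives a primitive $G\in\cE$.

By Lemma~\ref{lem:regulator}, $\rho^\vee$ has a primitive $G^\vee\in G+A$. Suppose that $p^MG\in A$ with $M>0$. Then $p^MG$ and $p^MG^\vee$ have the same reduction. By Lemma~\ref{lem:local} this reduction is regular everywhere, so it is constant. Subtracting a constant lowers $M$, and (a) follows. \qed

\subsection{Proof of Theorem~\ref{thm:integral}}

The first assertion follows from Lemma~\ref{lem:regulator} and Theorem~\ref{thm:criterion}.

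For the second, \eqref{eq:intertwine} shows that $\hat X$ and $\hat Y$ preserve $T$-regularity. They create no poles outside $\cR$ and the punctures. At a puncture, $\partial y$ is regular and $\nabla_x$ does not raise pole orders, so $\hat X$ and $\hat Y$ raise pole orders by a bounded amount. By the proof of Lemma~\ref{lem:V}, the $(M+1)^2$ symbols $\hat X^i\hat Y^j\Phi_1$ with $0\le i,j\le M$ lie in a free $K[[t]]$-module of rank $O(M)$. For large $M$, the series
\[
X^i\,Y_q\,\sigma(Y_q)\cdots\sigma^{j-1}(Y_q),\qquad 0\le i,j\le M,
\]
are therefore linearly dependent over $K[[t]]$.

Their coefficients are $v$-integral for $v\nmid N$ and have poles in a fixed finite set. After we enlarge $N$, their Laurent coefficients in a local parameter at $b$ lie in $\cO_K[1/N][[t]]$. Cramer's rule then gives a non-trivial relation over this ring. We divide it by a power of $t$ so that it is non-zero at $t=0$. Its value there is a polynomial that vanishes on the curve, and so it is divisible by $P$. \qed

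\subsection{Proof of Theorem~\ref{thm:OV}}

The completed local ring of the model at the reduction of $b$ is $W[[X]]$, and $\kappa$ is generated there by $\sqrt{dX}$. Choose the basis $f_1,\dots,f_n$ of $V_n(L)$ for which $f_i/U$ has polar part $X^{-i}\sqrt{dX}$. By Proposition~\ref{prop:global},
\[
f_i\in U\cdot\big(X^{-i}+W[[X,t]]\big)\sqrt{dX}.
\]
An alternating power series over $W[[t]]$ is divisible by the Vandermonde determinant. Lemma~\ref{lem:V} therefore gives
\[
Z=w\prod_{i=1}^ne^{S_0(X_i)/\hbar}\,U(X_i),\qquad w\in W[[X_1,\dots,X_n,t]],\quad w|_{X=0}=1 .
\]
We have $(1-\phi/p^2)S_0=G$, because both sides have derivative $\ell(Y)$ and vanish at $b$. By \eqref{eq:U},
\[
\Big(1-\frac\phi p\Big)\log Z=\ell(w)+\Big(\frac1t+\frac12-\frac t{12}\Big)\sum_{i=1}^nG(X_i).
\]
This proves the first assertion.

Now let $K=\bQ$, and let $\Psi_d$ be the substitution $X_i\mapsto X_i^d$, $q\mapsto q^d$. M\"obius inversion of \eqref{eq:OV} gives
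\[
\frac\Omega{q-1}=\prod_{l\text{ prime}}\Big(1-\frac{\Psi_l}l\Big)\log Z .
\]
Let $p$ be a good prime at which the regulator vanishes. By the first assertion, the factor $l=p$ sends $\log Z$ into $t^{-1}\bZ_p[[X_1,\dots,X_n,t]]$. The other factors preserve this module, because $l$ and $(q^l-1)/(q-1)$ are units in $\bZ_p[[t]]$. So $\Omega$ is $p$-integral. By Lemma~\ref{lem:regulator}, this holds for all primes outside a finite set that does not depend on $n$. \qed

\end{document}
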